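\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mcor}{Main Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tN}{\widetilde N}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Kru\v{z}kov's inequalities suffice]{Kru\v{z}kov's inequalities suffice: uniqueness and continuous dependence for anisotropic degenerate parabolic-hyperbolic equations with L\'evy noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anisotropic degenerate parabolic-hyperbolic equation; entropy solution; uniqueness; parabolic dissipation; continuous dependence; L\'evy noise.}

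\begin{document}
\begin{abstract}
In 1969 Vol'pert and Hudjaev introduced entropy inequalities of Kru\v{z}kov type for degenerate parabolic equations. For anisotropic diffusion, the known uniqueness theory requires three further properties: square integrability of a degenerate gradient, a chain rule, and an explicit dissipation term in the entropy inequality. We prove that all three follow from the original inequalities. Without noise, this gives uniqueness of bounded solutions in every dimension, for every locally Lipschitz flux and every locally bounded measurable nonnegative diffusion matrix. With multiplicative L\'evy noise it holds for all isotropic equations with Lipschitz coefficients, and for anisotropic equations with piecewise analytic coefficients. It follows that solutions depend continuously on the nonlinearities under uniform convergence, without strong convergence of their derivatives.
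\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Weak solutions of equations with degenerate diffusion are not unique, and one has to decide which admissibility condition selects the right one. We study this question, on a filtered probability space $(\Omega,\mathcal F,\{\mathcal F_t\},\mathbb P)$ satisfying the usual conditions, for the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
du+\dv f(u)\,dt-D^2\!:\!A(u)\,dt=\sigma(u)\,dW+\int_{|z|>0}\eta(u;z)\,\tN(dz,dt)&\text{in }\Pi_T,\\
u(0,\cdot)=u_0.
\end{cases}
\end{equation}
Here $\Pi_T=(0,T)\times\R^d$, $D^2\!:\!A(u)=\sum_{i,j}\partial_i\partial_jA_{ij}(u)$, and the symmetric matrix $a=A'$ is nonnegative. Both its rank and its kernel may vary with $u$. We write $\gamma=a^{1/2}$. The process $W$ is a real Brownian motion and $\tN=N-\pi(dz)\,dt$ is a compensated Poisson measure. The equation is \emph{isotropic} if $A$ is a scalar function times the identity.

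\subsection{Deterministic Equations}
Suppose that $\sigma=\eta=0$. Vol'pert and Hudjaev \cite{VH} proposed the inequalities
\begin{equation}\label{VH}
\partial_t|u-k|+\dv\big[\operatorname{sgn}(u-k)(f(u)-f(k))\big]-D^2\!:\!\big[\operatorname{sgn}(u-k)(A(u)-A(k))\big]\le0,\qquad k\in\R,
\end{equation}
and constructed BV solutions that satisfy them. For $A=0$ these inequalities determine a bounded solution, by Kru\v{z}kov's theorem \cite{Kr}. For $A\ne0$, Wu and Yin \cite{WY} proved uniqueness of BV solutions in one dimension. Carrillo \cite{Ca} treated isotropic equations in any dimension, for solutions with $\nabla A(u)\in L^2$. He recovered the parabolic dissipation by testing the equation with functions of $A(u)$. For a degenerate matrix $A$ such test functions are not available, since they need not be differentiable in all directions.

The anisotropic theory was therefore built on stronger definitions. Already for $\partial_tu+\dv f(u)=\partial_1^2u$, Escobedo, V\'azquez and Zuazua \cite{EVZ} replaced the constant $k$ by a function. For general $A$, Chen and Perthame \cite{CP} proved uniqueness under three additional requirements:
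\begin{enumerate}
\item[(a)] $g:=\dv\int_0^u\gamma(k)\,dk$ is square integrable;
\item[(b)] the chain rule $\dv\int_0^u\varphi(k)\gamma(k)\,dk=\varphi(u)g$ holds;
\item[(c)] every convex entropy $\beta$ is dissipated at least at the rate $\beta''(u)|g|^2$.
\end{enumerate}
See also \cite{BK,PS,CK}. To our knowledge, it has remained open whether \eqref{VH} alone determines the solution.

The question matters for stability. The inequalities \eqref{VH} survive uniform convergence of $f$ and $A$, whereas (a)--(c) involve $\sqrt{A'}$. In the isotropic case, continuous dependence under uniform convergence goes back to B\'enilan and Crandall \cite{BC}; see \cite{ABKO} for equations with convection. The estimates of Cockburn and Gripenberg \cite{CG}, and their anisotropic version \cite{CK}, require the square roots of the derivatives to be close.

\subsection{Degenerate Stochastic Balance Laws}
Isotropic equations with noise were shown to be well posed in \cite{BVW,BMV}. Koley, Majee and Vallet \cite{KMV}, whose paper is our starting point, proved a continuous dependence estimate for them in terms of $\|f'-\tilde f'\|_\infty$ and $\|A'-\tilde A'\|_\infty^{1/2}$. Anisotropic equations with Wiener noise are studied in \cite{DHV,CPa,EKM}. In these works the parabolic regularity and dissipation are part of the definition of a solution. We remove them from the definition.

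\begin{defi}[Entropy fluxes]
An \emph{entropy} is a convex $\beta\in C^2(\R)$ with $\beta''$ compactly supported. Its fluxes are $f_\beta(u)=\int_0^u\beta'f'\,dk$ and $A_\beta(u)=\int_0^u\beta'a\,dk$; additive constants in them play no role. We also set
\[
\mathcal L\beta(u)=\tfrac12\sigma^2(u)\beta''(u)+\int\big[\beta(u+\eta(u;z))-\beta(u)-\eta(u;z)\beta'(u)\big]\,\pi(dz).
\]
\end{defi}

Let $w(x)=e^{-\sqrt{1+|x|^2}}$. This weight lets us treat bounded and square integrable solutions together.

\begin{defi}[Kru\v{z}kov solution]\label{def}
A predictable process $u$ with $\operatorname{ess\,sup}_t\E\int u^2w\,dx<\infty$ is a \emph{Kru\v{z}kov solution} of \eqref{eq} if $\mathcal E(\beta,\psi)\ge0$ a.s.\ for every entropy $\beta$ and every $0\le\psi\in C_c^\infty([0,T)\times\R^d)$, where
\begin{align*}
\mathcal E(\beta,\psi)={}&\int\beta(u_0)\psi(0,x)\,dx+\int_{\Pi_T}\big\{\beta(u)\partial_t\psi+f_\beta(u)\cdot\nabla\psi+A_\beta(u)\!:\!D^2\psi+\mathcal L\beta(u)\,\psi\big\}\,dx\,dt\\
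&+\int_0^T\!\!\int\beta'(u)\sigma(u)\psi\,dx\,dW+\int_0^T\!\!\iint\big[\beta(u+\eta(u;z))-\beta(u)\big]\psi\,dx\,\tN(dz,dt).
\end{align*}
\end{defi}

For bounded $u$ and no noise, this is exactly \eqref{VH} with initial value $u_0$.

\subsection{Scope and Outline of the Paper}
We show that Kru\v{z}kov solutions satisfy (a), (b) and (c). The proof has two stages.

First, we truncate $u$ to a short interval of levels. The truncation is almost an indicator function, so $L^2$ bounds on its increments are also $L^1$ bounds. We obtain such bounds from a Fourier estimate whose constant does not depend on the flux or on the diffusion matrix. This gives (a), (b), and (c) up to a constant factor.

Second, we remove the factor. Where $g$ is close to a constant $p$, the diffusive flux $\gamma(u)g$ is close to the convective flux $\gamma(u)p$. If the dissipation were smaller than $|g|^2$, we could convert part of the diffusion into convection and obtain an equation with positive diffusion and almost no dissipation. The first estimate holds for every flux, so it applies to this equation and forces $g=0$.

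The defect measure used below is that of Lions, Perthame and Tadmor \cite{LPT}. The bilinear functional in the Fourier estimate is a variant of the interaction identities of Tartar \cite{Ta} and of Golse and Perthame \cite{GP}.

The results are stated in Section~\ref{s2}. Section~\ref{s3} contains the Fourier estimate and Section~\ref{s4} proves (a)--(c). Uniqueness and continuous dependence follow in Section~\ref{s5}. Section~\ref{s6} characterizes the entropy solution by the comparison principle.

\section{Technical Framework and Statement of the Main Results}\label{s2}
We put $a=A'$ where the derivative exists and $a=0$ elsewhere. Matrices carry the Frobenius norm, and their divergence is taken row by row. Our assumptions are the following.
\begin{enumerate}
\item[A.1] $u_0$ is $\mathcal F_0$-measurable and $\E\int u_0^2w\,dx<\infty$.
\item[A.2] $f$ and $A$ are Lipschitz and vanish at $0$. The matrices $A(k)$ are symmetric and $a\ge0$.
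\item[A.3] $\sigma$ is Lipschitz, $\sigma(0)=\eta(0;z)=0$, and $\int(1\wedge z^2)\,\pi(dz)<\infty$. For some $\eta_*<1$,
\[|\eta(u;z)-\eta(v;z)|\le\eta_*|u-v|(1\wedge|z|).\]
\item[A.4] If noise is present, then for almost every $k\in\R$ one of the following holds: $a(k)=0$; $a(k)$ is invertible; $f$ and $A$ are real analytic near $k$.
\end{enumerate}

\begin{rem}
Without noise we take $\Omega$ to be a point, and A.4 is void. For bounded solutions it is then enough that $f$ and $A$ be locally Lipschitz. With noise, A.4 holds for every isotropic equation and for all piecewise analytic coefficients. We do not know whether it can be dropped.
\end{rem}

\begin{mthm}[Parabolic dissipation is automatic]
Assume A.1--A.4 and let $u$ be a Kru\v{z}kov solution of \eqref{eq}.
\begin{enumerate}
\item[(i)] There is a predictable vector field $g$ with $\E\int_{\Pi_T}|g|^2w<\infty$ such that a.s., for every bounded Borel function $\varphi$,
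\begin{equation}\label{chain}
\dv\int_0^u\varphi(k)\gamma(k)\,dk=\varphi(u)\,g\qquad\text{in }\mathcal D'(\Pi_T).
\end{equation}
\item[(ii)] For all $\beta$ and $\psi$ as in Definition~\ref{def}, a.s.,
\[\mathcal E(\beta,\psi)\ge\int_{\Pi_T}\beta''(u)\,|g|^2\,\psi\,dx\,dt.\]
\end{enumerate}
\end{mthm}

\begin{mcor}[Uniqueness and continuous dependence]
Assume A.1--A.4.
\begin{enumerate}
\item[(i)] Problem \eqref{eq} has at most one Kru\v{z}kov solution. Two solutions with data $u_0$ and $\tilde u_0$ satisfy, for a.e.\ $t$,
\begin{equation}\label{contr}
\E\int(u(t)-\tilde u(t))_+\,w\,dx\le e^{Ct}\,\E\int(u_0-\tilde u_0)_+\,w\,dx,
\end{equation}
where $C$ depends only on $d$ and the Lipschitz constants of $f$ and $A$.
\item[(ii)] Let $(f_n,A_n,\sigma_n,\eta_n)$ satisfy A.2--A.4 with common Lipschitz constants and converge to $(f,A,\sigma,\eta)$ locally uniformly in $u$, for each $z$. Let $u_{0,n}$ be deterministic, uniformly bounded, and convergent to $u_0$ in $L^1_{\rm loc}$. If $u_n$ are corresponding Kru\v{z}kov solutions, then \eqref{eq} has a Kru\v{z}kov solution $u$, and
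\[\E\int_{\Pi_T}|u_n-u|\,w\,dx\,dt\to0.\]
\end{enumerate}
\end{mcor}

In particular, a bounded function that satisfies \eqref{VH} is determined by its initial value, and it is the solution of Chen and Perthame. Neither BV regularity nor any nondegeneracy is assumed.

\begin{rem}
Part (ii) gives no rate, but it allows merely weak convergence of the diffusion matrices. For example, let $d=2$ and let $a_n(k)$ be the orthogonal projection onto $(\cos nk,\sin nk)$. Then the solutions converge to the solution with diffusion $\frac12\Delta u$. Here $a_n^{1/2}=a_n\rightharpoonup\frac12I$, so lower semicontinuity in (c) gives only the dissipation $\frac14|\nabla u|^2$, half of what is needed.
\end{rem}

\section{A Priori Estimates}\label{s3}
Fix a Kru\v{z}kov solution $u$ and put $\chi_k=\one_{\{u>k\}}$. On $\Pi_T\times\R$ define the random measures
\[
\nu=\delta_{u(t,x)}(dk)\,dx\,dt,\qquad
q=\Big(\int|u+\eta-k|\,\one_{\{k\text{ between }u\text{ and }u+\eta\}}\,\pi(dz)\Big)\,dk\,dx\,dt,
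\]
where $\eta=\eta(u;z)$. The graph of $u$ is Lebesgue null, so $q\perp\nu$. For a measure $\mu$ on $\Pi_T\times\R$, let $\langle\mu,\varphi\rangle$ denote the measure on $\Pi_T$ obtained by integrating $\varphi(k)$ in the last variable.

\begin{lem}\label{defect}
There is an adapted random measure $m\ge0$ on $[0,T)\times\R^d\times\R$ such that $\E\int w\,dm<\infty$ and $\mathcal E(\beta,\psi)=\int\beta''\psi\,dm$. Whenever $\beta''$ is bounded, Borel and compactly supported,
\begin{equation}\label{bal}
d\beta(u)+\big(\dv f_\beta(u)-D^2\!:\!A_\beta(u)\big)\,dt=-\langle m-\tfrac12\sigma^2\nu-q,\beta''\rangle+dM_\beta,
\end{equation}
where $dM_\beta=\beta'(u)\sigma(u)\,dW+\int[\beta(u+\eta)-\beta(u)]\,\tN(dz,dt)$.

Without noise, $m=m_k\,dk$, where $m_k\ge0$ is defined for every $k$ and $\int\psi\,dm_k$ is locally bounded in $k$. In that case \eqref{bal} holds, with right side $-\int m_k\,\beta''(dk)$, whenever $\beta''$ is a compactly supported signed measure.
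\end{lem}

\begin{proof}
If $\beta$ is affine, then $\pm\beta$ are entropies and $\mathcal E(\beta,\psi)=0$. So $\mathcal E$ is a nonnegative bilinear form in $(\beta'',\psi)$. On countable dense families this holds outside one null set, and the form is represented there by a Radon measure $m$. Continuity in probability extends the identity to all $\beta$ and $\psi$, and a monotone class argument extends it to bounded Borel $\beta''$. This is \eqref{bal}. The definition of $\mathcal E$ shows that $m$ is adapted. To bound $\E\int w\,dm$, take expectations, let $\beta''\uparrow1$, and let $\psi$ tend to $w$ times a nonincreasing cutoff in time. Without noise, let $\beta\to(\cdot-k)_+$ to define $m_k$, and then integrate in $k$.
\end{proof}

After mollification in $x$, the function $\beta(u)$ agrees $\mathbb P\otimes dt$-a.e.\ with a c\`adl\`ag semimartingale, and we always use that version. Suppose that $X=M+V$ and $\tilde X=\tilde M+\tilde V$, with $M,\tilde M$ martingales and $V,\tilde V$ of finite variation. We use the product rule in the form
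\begin{equation}\label{prod}
d(X\tilde X)=X_-\,d\tilde M+\tilde X_-\,dM+d[M,\tilde M]+\tilde X\,dV+(X_-+\Delta M)\,d\tilde V .
\end{equation}

The next lemma is the basic estimate. For an event $\Omega'\in\mathcal F$, let $\|\cdot\|_{\Omega'}$ be the norm of $L^2(\Omega'\times\Pi_T)$, with an additional integration in $\pi(dz)$ for functions of $z$.

\begin{lem}\label{fourier}
Let $\bar a\ge0$ be a symmetric matrix and $\bar\nabla=\bar a^{1/2}\nabla$. Let $r\le d$, let $c,b_1,\dots,b_r\in\R^d$, and put $b_0=0$. Suppose that, for $0\le i\le r$,
\begin{align}
dv_i&+\big(c\cdot\nabla v_i+b_i\cdot\nabla v_0-a_i\!:\!D^2v_0\big)\,dt\notag\\
&=\Big(\sum_{j=1}^rb_j\cdot\nabla F_{ij}+\bar\nabla^2\!:\!E_i+\bar\nabla\cdot G_i\Big)dt+\mu_i+Z_i\,dW+\int K_i\,\tN(dz,dt),\label{sys}\\
Z_i&=n_i\cdot\bar\nabla v_0+\bar\nabla\cdot H_i+I_i.\notag
\end{align}
Here all functions are predictable and square integrable, and the $\mu_i$ are adapted measures with integrable total variation. All of them are supported in a fixed compact set $\mathcal K\subset\Pi_T$. The symmetric matrices $a_i$ and the vectors $n_i$ are constant, and for all $\xi\in\R^d$,
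\begin{equation}\label{struct}
|v_i|+|K_i|+|n_i|\le C_0,\qquad \pm a_i\le C_0\bar a,\qquad
a_0\xi\cdot\xi-\tfrac12(n_0\cdot\bar a^{1/2}\xi)^2\ge C_0^{-1}\,\bar a\xi\cdot\xi .
\end{equation}
Then, for every $\Omega'\in\mathcal F$, $\tau>0$ and $|y|\le1$,
\begin{equation}\label{incr}
\big\|v_0(\cdot,\cdot+\sqrt\tau\,\bar a^{1/2}y)-v_0\big\|_{\Omega'}^2\le C\,(S_1+\tau S_2)+C_{\mathcal K}\,\tau S_3,
\end{equation}
where
\[
S_1=\|(v_1,\dots,v_r,F,E,H)\|_{\Omega'}^2,\quad
S_2=\|(G,I,K)\|_{\Omega'}^2+\E\Big[\one_{\Omega'}\sum_i|\mu_i|(\Pi_T)\Big],\quad
S_3=\|(Z,K)\|_\Omega .
\]
The constant $C$ depends only on $d$ and $C_0$, and $C_{\mathcal K}$ depends in addition on $\mathcal K$.
\end{lem}

\begin{proof}
Mollification in $x$ preserves the hypotheses and does not increase the norms, so we may assume smoothness in $x$. Let $\xi$ be the Fourier variable dual to $x$, and put
\[
\alpha=\tau\,\bar a\xi\cdot\xi,\qquad B_j=\tau\,b_j\cdot\x\qquad\Lambda=\alpha+|B|,
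\]
where $B_j=\tau\,b_j\cdot\xi$, $B=(B_1,\dots,B_r)$. Define
\[
P=\int_0^\infty e^{-l(1+\alpha)-l^2|B|^2/2}\,dl\asymp\frac1{1+\Lambda},\qquad
Q=\int_0^\infty l\,e^{-l(1+\alpha)-l^2|B|^2/2}\,dl\asymp\frac1{(1+\Lambda)^2}.
\]
If $X$ is a standard Gaussian vector in $\R^r$, then $e^{-l^2|B|^2/2}$ and $\mathrm ilB_je^{-l^2|B|^2/2}$ are the means of $e^{\mathrm ilX\cdot B}$ and $X_je^{\mathrm ilX\cdot B}$. Also $e^{-l\alpha}$ is a characteristic function. Hence $P$ and $\mathrm iB_jQ$ are Fourier transforms of real measures of total variation at most one. These multipliers and their adjoints are therefore contractions of $L^2$ and of $L^\infty$.

We apply \eqref{prod} to
\[
\tau\int\Big(\tfrac12P|\hat v_0|^2+Q\sum_{j=1}^r\operatorname{Re}\big(\hat v_j\,\overline{\mathrm iB_j\hat v_0}\big)\Big)\,d\xi,
\]
which vanishes near $t=0$ and near $t=T$. The terms containing $c$ cancel. Put $V=|\hat v_0|$ and
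\[
U^2=\sum_{j\ge1}|\hat v_j|^2+|\hat F|^2+|\hat E|^2+|\hat H|^2+\tau\big(|\hat G|^2+|\hat I|^2\big).
\]
Apart from the term with $c$, the $dt$ coefficient of $\tau\,d\hat v_i$ is
\[
-\mathrm iB_i\hat v_0-\tau(a_i\xi\cdot\xi)\hat v_0+O\big((\Lambda+\sqrt\alpha)U\big),\qquad B_0=0.
\]
Moreover $\sqrt\tau\hat Z_i=\mathrm i\sqrt\tau\,(n_i\cdot\bar a^{1/2}\xi)\hat v_0+O((1+\sqrt\alpha)U)$. By \eqref{struct}, the drift and the Brownian covariation contribute to $\frac\tau2|\hat v_0|^2$ at most
\[
-C_0^{-1}\alpha V^2+C(\Lambda+\sqrt\alpha)UV+C(1+\Lambda)U^2 .
\]
In $\tau\sum_j\operatorname{Re}(\hat v_j\,\overline{\mathrm iB_j\hat v_0})$, the products containing $a_j$ or $n_j\otimes n_0$ and two factors $\hat v_0$ are purely imaginary. The contribution to this sum is thus at most
\[
-|B|^2V^2+C|B|\big((\Lambda+\sqrt\alpha)UV+(1+\Lambda)U^2\big).
\]
Let $D=(\Lambda+\sqrt\alpha)/(1+\Lambda)$. Then $\frac14\min(\alpha,1)\le D^2\le C(P\alpha+Q|B|^2)$. After multiplication by $P$ and $Q$, the two contributions add up to at most
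\[
-C^{-1}D^2V^2+CDUV+CU^2\le-C^{-1}\min(\alpha,1)V^2+CU^2,
\]
with a larger $C$ on the right.

Three kinds of terms remain. The measures $\mu_i$ are paired with functions bounded by $C$, because the multipliers act on $L^\infty$; they contribute at most $C\tau\sum_i|\mu_i|(\Pi_T)$. The compensator of the jump covariation is at most $C\tau\iiint|K|^2\,\pi(dz)\,dx\,dt$. Finally there is a martingale $\tau M$, which includes the compensated jump covariation. Its integrands are bounded by $C\int|Z|\,dx$ and $C\int|K|\,dx$. By the Cauchy--Schwarz inequality on $\mathcal K$ and the It\^o isometry, $\E|M_T|\le C_{\mathcal K}S_3$.

Multiply by $\one_{\Omega'}$ and take expectations. Since $|e^{\mathrm i\sqrt\tau\,\bar a^{1/2}y\cdot\xi}-1|^2\le4\min(\alpha,1)$, Plancherel's theorem gives \eqref{incr}.
\end{proof}

\section{Proof of the Main Theorem}\label{s4}
Consider the vector distribution $\mathbf X=\gamma(k)\nabla_x\chi_k\,dk$ on $\Pi_T\times\R$. The chain rule \eqref{chain} says that $\mathbf X=g\,\nu$. Both parts of the theorem follow from one inequality.

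\begin{prop}\label{key}
Let $\theta>0$ and $p,s\in\R^d$ satisfy $|s|^2<2\theta$, with $s=0$ if there is no noise. Suppose either that part \textup{(i)} of the Main Theorem holds, or that $(\theta,p,s)=(1,0,0)$, in which case $g$ drops out of every formula. Put
\[
e=\big|m-\tfrac12\sigma^2\nu-(1-\theta)(p\cdot g)\nu\big|+q+\big((1-\theta)^2|g-p|^2+|\sigma-s\cdot g|^2\big)\nu .
\]
Then a.s.\ $\mathbf X$ is a Radon measure, and
\begin{equation}\label{keyineq}
|\mathbf X|\le C\,(R^{-1}\nu+R\,e)\qquad\text{for all }R>0 .
\end{equation}
The constant $C=C(d,\theta,s)$ is locally bounded on $\{|s|^2<2\theta\}$.
\end{prop}

\begin{proof}
Fix $R>0$, $\Omega'\in\mathcal F$ and $\zeta\in C_c^\infty(\Pi_T;[0,1])$. For a random measure $\mu\ge0$ on $\Pi_T\times\R$, define a measure on $\R$ by
\[\mu^\flat(S)=\E\Big[\one_{\Omega'}\int_{\Pi_T\times S}\zeta\,d\mu\Big].\]
Let $[\mu]$ be the density of its absolutely continuous part. We claim that for a.e.\ $k_0$,
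\begin{equation}\label{claim}
\E\Big[\one_{\Omega'}\int\zeta^2\,d|\gamma(k_0)\nabla\chi_{k_0}|\Big]\le C\big(R^{-1}[\nu](k_0)+R\,[e](k_0)\big).
\end{equation}
The inner integral is defined by duality, with values in $[0,\infty]$.

The claim implies the proposition. Indeed, integrate \eqref{claim} over $k_0\in S$ and let $\zeta\uparrow\one_{\mathcal O}$, with $\mathcal O\Subset\Pi_T$ open. Since $\Omega'$ is arbitrary, \eqref{keyineq} holds a.s.\ on $\mathcal O\times S$. Countably many $\mathcal O$, $S$ and $R$ suffice to obtain it as an inequality between measures.

\smallskip
\emph{Step 1: the interval of levels.}
There is nothing to prove if $a(k_0)=0$. By A.4 we may assume one of three cases:
\begin{center}
(D) there is no noise;\qquad (A) $f,A$ are analytic near $k_0$;\qquad (N) $a(k_0)$ is invertible.
\end{center}
Let $J=[k_0,k_0+\kappa]$. All asymptotic notation refers to $\kappa\downarrow0$. We take $k_0$ to be a Lebesgue point of $\gamma$, and a point at which
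\begin{equation}\label{leb}
\big|\mu^\flat-[\mu](k_0)\,dk\big|(J)=o(\kappa)\qquad\text{for }\mu=\nu,\ e .
\end{equation}
We also require that the expectations of $\nu$, $q$ and, when $g$ is present, $|g|^2\nu$ give mass $O(\kappa)$ to $\operatorname{supp}\zeta\times J$. Almost every $k_0$ has these properties. Put $\bar a=\kappa^{-1}\int_Ja\,dk$, so that $\bar a\to a(k_0)$.

In cases (A) and (N), let $\cG=\R$ and let $\lambda$ be the uniform probability measure on $J$.

In case (D), approximate continuity provides, for a.e.\ $k_0$, a Borel set $\cG\ni k_0$ of density one at $k_0$ with the following properties. The measures $\nu^\flat$ and $e^\flat$ are absolutely continuous on $\cG$. The restrictions of $\gamma$ and $[e]$ to $\cG$ are continuous at $k_0$. Finally,
\begin{equation}\label{slice}
\int\zeta\,d\big|m_k-(1-\theta)\,p\cdot\gamma(k)\nabla\chi_k\big|\le[e](k)\qquad\text{for }k\in\cG .
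\end{equation}
The last property can be arranged because the inequality holds for a.e.\ $k$: test $m-(1-\theta)p\cdot\mathbf X$ with countably many functions of $(t,x)$ and differentiate in $k$. We let $\kappa\downarrow0$ with $k_0+\kappa\in\cG$. Fix $\eps>0$ and put
\[
\rho=\nu^\flat+\eps\,dk,\qquad \lambda=\frac{\rho|_J}{2\rho(J)}+\frac14\big(\delta_{k_0}+\delta_{k_0+\kappa}\big).
\]
By \eqref{leb}, $\lambda(J\setminus\cG)\to0$.

In case (A), the matrix $a$ has locally constant rank outside a discrete set, so we may assume that $\gamma$ is analytic near $k_0$. Let $\mathcal V$ be the span of $1$, $k$ and the components of $f$ and $\gamma$. We may also assume that the Wronskian of a basis of $\mathcal V$ does not vanish at $k_0$. After $J$ is rescaled to $[0,1]$, a suitable basis then converges uniformly to the monomials of degree less than $\dim\mathcal V$. Consequently, for small $\kappa$,
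\begin{equation}\label{equiv}
\sup_Jh^2\le\frac{C(d)}{\kappa^3}\int_Jh^2(k)\,(k-k_0)(k_0+\kappa-k)\,dk\qquad\text{for all }h\in\mathcal V .
\end{equation}

\smallskip
\emph{Step 2: converting diffusion into convection.}
Let $\vartheta=\theta$ on $\cG$ and $\vartheta=1$ elsewhere. Put
\[
\ell(k)=(1-\vartheta(k))\gamma(k)p,\qquad\tilde f=f-\ell .
\]
The function $\tilde f$ is only a locally bounded Borel function. In all three cases,
\begin{equation}\label{flat}
\|\tilde f-\tilde f(k_0)\|_{L^2(\lambda)}\to0 .
\end{equation}
Let $h\in L^2(\lambda)$ have mean zero and norm at most $C$; in cases (A) and (N) we require $|h|\le C$. Define
\[
\beta(u)=\frac1\kappa\int(u-k)_+\,h(k)\,\lambda(dk),\qquad\beta'(u)=\frac1\kappa\int_{k<u}h\,d\lambda .
\]
Then $|\beta|\le C$ and $|\beta'|\le C\kappa^{-1}\one_J$. Set
\[
\tilde f_\beta(u)=\int_{k<u}\big(\tilde f(u)-\tilde f(k)\big)\beta''(dk),\qquad
\tilde A_\beta(u)=\int_{-\infty}^u\beta'\vartheta a\,dk .
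\]
Up to an additive constant,
\[f_\beta(u)-\tilde f_\beta(u)=\beta'(u)\ell(u)-\int\chi_k\,\ell(k)\,\beta''(dk).\]
By \eqref{chain}, which is not needed if $\theta=1$,
\[\dv(A_\beta-\tilde A_\beta)(u)=(1-\vartheta(u))\beta'(u)\gamma(u)g .\]
Hence \eqref{bal} becomes
\begin{equation}\label{mod}
d\beta(u)+\big(\dv\tilde f_\beta(u)-D^2\!:\!\tilde A_\beta(u)\big)\,dt=\dv Y_\beta\,dt+\mu_\beta+dM_\beta,
\end{equation}
where
\begin{align*}
Y_\beta&=(1-\vartheta(u))\,\beta'(u)\,\gamma(u)(g-p),\\
\mu_\beta&=-\langle m-\tfrac12\sigma^2\nu-q,\beta''\rangle+\int\ell(k)\cdot\nabla\chi_k\,\beta''(dk).
\end{align*}
We claim that
\begin{equation}\label{err}
\E\Big[\one_{\Omega'}\int\zeta\,d|\mu_\beta|\Big]+\|\zeta\,\bar a^{-1/2}Y_\beta\|_{\Omega'}^2\le\frac C\kappa\big([e](k_0)+o(1)\big).
\end{equation}
In cases (A) and (N), the first term is at most $C\kappa^{-2}e^\flat(J)$. In case (D), the Cauchy--Schwarz inequality bounds it by $C\kappa^{-1}$ times the $L^2(\lambda)$ norm of
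\[k\mapsto\int\zeta\,d|m_k-\ell(k)\cdot\nabla\chi_k| .\]
On $\cG$ this function is at most $[e](k)$, by \eqref{slice}. Off $\cG$ it equals $\int\zeta\,dm_k$, which is bounded. Since $\lambda(J\setminus\cG)\to0$, the required bound follows.

In the second term, $\bar a^{-1/2}$ denotes the pseudoinverse. The range of $\gamma(k)$ lies in that of $\bar a$ for a.e.\ $k\in J$, and for every $k\in J$ in cases (A) and (N). Thus $Y_\beta$ lies in the range of $\bar a$ a.e.\ on $\{\zeta>0\}$. The function $\Upsilon(k)=|\bar a^{-1/2}\gamma(k)|^2$ satisfies $\int_J\Upsilon\,dk\le d\kappa$, and the second term is at most $C\kappa^{-2}\int_{J\cap\cG}\Upsilon\,de^\flat$. In case (D) we conclude by the choice of $\cG$. In cases (A) and (N), $\Upsilon$ stays bounded on $J$, by \eqref{equiv} or by invertibility, and we conclude by \eqref{leb}. This proves \eqref{err}.

\smallskip
\emph{Step 3: the entropies.}
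Let $\bar k$ and $\varsigma^2$ be the mean and the variance of $\lambda$. Then $\varsigma^2\ge\kappa^2/12$. Put $h_0(k)=\kappa(\bar k-k)/\varsigma^2$. The corresponding $\beta_0$ increases from $0$ below $J$ to $1$ above $J$, and
\begin{equation}\label{coerc}
\int\beta_0'\,a\,dk\ge C(d)^{-1}\,\bar a .
\end{equation}
In case (D) this holds because the two atoms of $\lambda$ give $\beta_0'\ge1/(4\kappa)$ inside $J$. Otherwise $\beta_0'(k)=6\kappa^{-3}(k-k_0)(k_0+\kappa-k)$ on $J$. Then \eqref{coerc} follows from \eqref{equiv} in case (A), and from the convergence of $\int\beta_0'a\,dk$ to $a(k_0)$ in case (N).

In cases (D) and (A), project the components of $\tilde f$ onto the orthogonal complement of $\{1,k\}$ in $L^2(\lambda)$. Let $h_1,\dots,h_r$, with $r\le d$, be an orthonormal basis of the span of the projections. Then
\[
\tilde f(k)=\text{const}+c\,k-\kappa\sum_{j=1}^rb_jh_j(k)\qquad\lambda\text{-a.e.},
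\]
for some vectors $c$ and $b_j$. In case (A) this holds everywhere on $J$, and $|h_j|\le C$ by \eqref{equiv}. Let $\beta_j$ correspond to $h_j$. It vanishes outside $J$, since $h_j\perp1,k$. By orthogonality, $\tilde f_{\beta_0}=c$ and $\tilde f_{\beta_j}=b_j$ above $J$. Therefore, for $0\le i\le r$ and with $b_0=0$,
\begin{equation}\label{flux}
\tilde f_{\beta_i}(u)=c\,\beta_i(u)+b_i\,\beta_0(u)+\sum_jb_j\tilde F_{ij}(u),\qquad|\tilde F_{ij}|\le C(1+|h_j|)\one_J ,
\end{equation}
a.e.\ on $\{\zeta>0\}$. In case (D) we have $\nu^\flat|_J\le2\rho(J)\lambda$. So in both cases
\begin{equation}\label{Fest}
\|\zeta\tilde F(u)\|_{\Omega'}^2\le C\kappa\big([\nu](k_0)+\eps+o(1)\big).
\end{equation}

In all cases the definition of $\tilde f_\beta$ gives
\begin{equation}\label{fsize}
|\tilde f_{\beta_i}(u)|\le\frac C\kappa\Big(|\tilde f(u)-\tilde f(k_0)|\,\one_J(u)+\|\tilde f-\tilde f(k_0)\|_{L^2(\lambda)}\Big).
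\end{equation}
In case (N), take $r=0$ and let $c$ be the value of $\tilde f_{\beta_0}$ above $J$. The remainder $Y^*=c\beta_0(u)-\tilde f_{\beta_0}(u)$ vanishes unless $u\in J$. By \eqref{leb}, \eqref{flat} and \eqref{fsize}, $\|\zeta\bar a^{-1/2}Y^*\|_{\Omega'}^2=o(1/\kappa)$. We add $Y^*$ to $Y_{\beta_0}$, which preserves \eqref{err}.

For the diffusion, put $a_i=\int\beta_i'\vartheta a\,dk$. For the Brownian term, put $\Gamma_i(u)=\int_{-\infty}^u\beta_i'\,\gamma s\,dk$. Since $|\beta_i'|\le C\kappa^{-1}\one_J$, we can write
\[
\tilde A_{\beta_i}=a_i\beta_0+\bar a^{1/2}\tilde E_i\,\bar a^{1/2},\qquad
\Gamma_i=\bar a^{1/2}(n_i\beta_0+\tilde H_i),
\]
with $\pm a_i\le C\bar a$, $|n_i|\le C$ and $|\tilde E_i|+|\tilde H_i|\le C\one_J$. By \eqref{chain}, which is not needed if $s=0$,
\[
\beta_i'(u)\sigma(u)=\dv\Gamma_i(u)+\beta_i'(u)\big(\sigma(u)-s\cdot g\big).
\]
In case (D) we have $n_0=0$ and $a_0\ge\min(\theta,1)\int\beta_0'a\,dk$. Otherwise $\vartheta\equiv\theta$. As $\beta_0'$ is a probability density, the Cauchy--Schwarz inequality gives
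\[
a_0\xi\cdot\xi-\tfrac12(n_0\cdot\bar a^{1/2}\xi)^2\ge\big(\theta-\tfrac12|s|^2\big)\int\beta_0'\,a\xi\cdot\xi\,dk .
\]
Together with \eqref{coerc}, this is the last condition in \eqref{struct}.

\smallskip
\emph{Step 4: application of Lemma~\ref{fourier}.}
Multiply \eqref{mod} by $\zeta$. The functions $v_i=\zeta\beta_i(u)$ satisfy \eqref{sys} with $(F,E,H)=\zeta\,(\tilde F,\tilde E,\tilde H)(u)$ and
\begin{align*}
G_i&=\bar a^{-1/2}\big(\zeta Y_{\beta_i}-2\tilde A_{\beta_i}(u)\nabla\zeta\big),\\
\mu_i&=\zeta\mu_{\beta_i}+\big(\beta_i(u)\partial_t\zeta+(\tilde f_{\beta_i}(u)-Y_{\beta_i})\cdot\nabla\zeta+\tilde A_{\beta_i}(u)\!:\!D^2\zeta\big)\,dx\,dt,\\
I_i&=\zeta\beta_i'(u)\big(\sigma(u)-s\cdot g\big)-\Gamma_i(u)\cdot\nabla\zeta,\\
K_i&=\zeta\big(\beta_i(u+\eta)-\beta_i(u)\big).
\end{align*}
In case (N), the term $Y^*$ is added in $G_0$ and also in the factor $Y_{\beta_0}$ of $\mu_0$, where $\tilde f_{\beta_0}(u)$ is then replaced by $c\beta_0(u)$; this leaves $\mu_0$ unchanged. The constant $C_0$ depends only on $d$, $\theta$ and $s$, and is locally bounded.

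The terms containing derivatives of $\zeta$ contribute $o(1/\kappa)$ to $S_2$. For the flux this follows from \eqref{flat} and \eqref{fsize}; the other contributions are $O(1)$. If $L$ is the length of the part of $J$ between $u$ and $u+\eta$, then $|K_i|\le C\zeta L/\kappa$, while the integral of $|u+\eta-k|$ over that part is at least $L^2/2$. Hence $\|K\|_{\Omega'}^2\le C\kappa^{-2}q^\flat(J)$. Using \eqref{leb}, \eqref{err} and \eqref{Fest}, we obtain
\[
S_1\le C\kappa\big([\nu](k_0)+\eps+o(1)\big),\qquad
S_2\le\frac C\kappa\big([e](k_0)+o(1)\big),\qquad
S_3=O(\kappa^{-1/2}).
\]

Choose $\sqrt\tau=R\kappa$ and a unit vector $y$. We have $|v_0-\zeta\chi_{k_0}|\le\zeta\one_J(u)$, and $\zeta$ is Lipschitz. Also, the increments of $\chi_{k_0}$ take only the values $0$ and $\pm1$, so they equal their squares in absolute value. Dividing \eqref{incr} by $R\kappa$ therefore gives
\[
\E\Big[\one_{\Omega'}\int\zeta^2\,\frac{|\chi_{k_0}(t,x+R\kappa\,\bar a^{1/2}y)-\chi_{k_0}(t,x)|}{R\kappa}\,dx\,dt\Big]
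\le C\Big(\frac{[\nu](k_0)+\eps}R+R\,[e](k_0)\Big)+o(1).
\]
The difference quotients converge in distributions to $y\cdot\gamma(k_0)\nabla\chi_{k_0}$. Apply lower semicontinuity and Fatou's lemma, sum over the coordinate vectors $y$, and let $\eps\downarrow0$. This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of part \textup{(i)}]
Take $(\theta,p,s)=(1,0,0)$, so that $e\le m+q+2\sigma^2\nu$. Letting $R\downarrow0$ in \eqref{keyineq} shows that $|\mathbf X|$ vanishes on $\nu$-null sets. Hence $\mathbf X=g\nu$ for some $g=g(t,x)$. Let $m_0(t,x)$ be the density of the absolutely continuous part of $m$ with respect to $\nu$. Comparing densities in \eqref{keyineq}, and recalling that $q\perp\nu$, we find
\[|g|\le C\big(R^{-1}+R\,(m_0+\sigma^2(u))\big)\qquad\text{for all }R>0.\]
Thus $|g|^2\le C(m_0+\sigma^2(u))$, and $\E\int|g|^2w<\infty$ by Lemma~\ref{defect}. Integrating $\mathbf X=g\nu$ against $\varphi(k)$ gives \eqref{chain}. The case $\varphi=1$ shows that $g$ is a limit of predictable mollifications, so $g$ is predictable.
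\end{proof}

\begin{proof}[Proof of part \textup{(ii)}]
Now Proposition~\ref{key} applies to all admissible parameters. Compare densities in \eqref{keyineq} for rational $(\theta,p,s,R)$, and pass to the remaining values by continuity and the local boundedness of $C$. We find that a.s., at almost every $(t,x)$, and for all admissible parameters at once,
\begin{equation}\label{pt}
|g|\le\frac CR+CR\Big(\big|m_0-\tfrac12\sigma^2(u)-(1-\theta)p\cdot g\big|+(1-\theta)^2|g-p|^2+|\sigma(u)-s\cdot g|^2\Big).
\end{equation}
Suppose that $m_0<|g|^2$ at such a point. Then $g\neq0$, and we choose
\[
p=g,\qquad s=\frac{\sigma(u)\,g}{|g|^2},\qquad\theta=1-\frac{m_0}{|g|^2}+\frac{|s|^2}2 .
\]
These parameters are admissible, and the bracket in \eqref{pt} vanishes. Letting $R\to\infty$ gives $g=0$, a contradiction. Hence $m\ge|g|^2\nu$, which is (ii).
\end{proof}

\section{Proof of the Main Corollary}\label{s5}
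Given the Main Theorem, part (i) follows by the kinetic doubling of variables of Chen and Perthame \cite{CP}. We give the argument because their theorem does not include noise.

\begin{proof}[Proof of part \textup{(i)}]
Let $\tilde m$ and $\tilde g$ belong to $\tilde u$. Let $\varrho_\eps$ and $j_\delta$ be even mollifiers on $\R^d$ and $\R$, and let $H(v)=\int_{-\infty}^vj_\delta$. Consider the semimartingales
\[
X(x',k)=\int\varrho_\eps(x'-x)H(u(x)-k)\,dx,\qquad
\tilde X(x',k)=\int\varrho_\eps(x'-y)H(k-\tilde u(y))\,dy .
\]
Put $j=j_\delta*j_\delta$, $\Theta=(\cdot)_+*j$ and
\[\psi(x,y)=\int\varrho_\eps(x'-x)\varrho_\eps(x'-y)w(x')\,dx'.\]
Then $\iint X\tilde Xw\,dk\,dx'=\iint\Theta(u(x)-\tilde u(y))\psi\,dx\,dy$. We apply \eqref{prod} and \eqref{bal}, integrate against $w\,dk\,dx'$, and take expectations. The second moments and Lemma~\ref{defect} justify these integrations.

The function $\tilde X$ is nondecreasing in $k$, and $X_-+\Delta M$ is nonincreasing in $k$. For the latter, note that at a jump of $N$ it is a.s.\ the value of $X$ with $u+\eta$ in place of $u$, by predictability. After integration by parts in $k$, the measures $m$ and $\tilde m$ therefore make nonpositive contributions, and we may replace them by their minorants $|g|^2\nu$ and $|\tilde g|^2\tilde\nu$. For a function $\phi(k,l)$, write
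\[
I[\phi](x,y)=\iint_{k<u(x),\ l>\tilde u(y)}j(k-l)\,\phi(k,l)\,dk\,dl .
\]
For a.e.\ $t$, the increment of $\E\iint\Theta(u-\tilde u)\psi$ over $[0,t]$ is then at most the expectation of
\begin{align*}
\int_0^t\!\!\iint\Big\{&I[f'(k)]\cdot\nabla_x\psi+I[f'(l)]\cdot\nabla_y\psi+I[a(k)]\!:\!D_x^2\psi+I[a(l)]\!:\!D_y^2\psi\\
&-j(u-\tilde u)\big(|g|^2+|\tilde g|^2\big)\psi+\mathcal N\psi\Big\}\,dx\,dy\,dt' .
\end{align*}
With $v=u-\tilde u$ and $\Delta=\eta(u;z)-\eta(\tilde u;z)$, the It\^o terms add up to
\[
\mathcal N=\tfrac12j(v)\big(\sigma(u)-\sigma(\tilde u)\big)^2+\int\!\!\int_0^1(1-l)\,\Delta^2\,j(v+l\Delta)\,dl\,\pi(dz).
\]
By A.3, $|v+l\Delta|\ge(1-\eta_*)|v|$. Since $v^2j(v)\le C\delta$, it follows that $\mathcal N\le C\delta$. Next, $|g|^2+|\tilde g|^2\ge2g\cdot\tilde g$, and the chain rule for both solutions gives
\[
-\iint j(u-\tilde u)\,g\cdot\tilde g\,\psi\,dx\,dy=\iint I[\gamma(k)\gamma(l)]\!:\!(\nabla_x\otimes\nabla_y)\psi\,dx\,dy .
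\]
Let $\delta\downarrow0$. By continuity of translations in $L^1_{\rm loc}$, each of the quantities $I[\phi]$ tends to $\one_{\{u>\tilde u\}}\int_{\tilde u}^u\phi(k,k)\,dk$, and it is dominated by $C(1+|u|+|\tilde u|)$. The derivatives then combine into powers of $\nabla_x+\nabla_y$. These act only on $w$, and $|\nabla w|+|D^2w|\le Cw$. Thus the increment of $\E\iint(u-\tilde u)_+\psi$ is at most $C\int_0^t\E\iint(u-\tilde u)_+\psi$. Gronwall's lemma and the limit $\eps\downarrow0$ give \eqref{contr}.
\end{proof}

\begin{proof}[Proof of part \textup{(ii)}]
We first prove compactness in $\mathcal X=L^1(\Pi_T;w\,dx\,dt)$. Take $\beta(0)=\beta'(0)=0$ and $\beta''(u)=u^2\phi(|u|/L)$, where $\phi$ is a nonincreasing cutoff. Then $u^2\beta''(u)\le12\beta(u)$ and $\beta(2u)\le16\beta(u)$. So the fluxes and the It\^o term are bounded by $C\beta$, uniformly in $n$ and $L$. Gronwall's lemma and the limit $L\to\infty$ bound $\E\int u_n^4w\,dx$.

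Translates of solutions are solutions. Hence \eqref{contr} gives a common modulus of continuity in $x$, in the norm of $L^1(\Omega;\mathcal X)$. Equation \eqref{bal} with $\beta(u)=u$ bounds the time increments of $\varrho_\eps*u_n$ over a step $h$ by $C_\eps\sqrt h$ in the same norm. Together these give a common modulus in $(t,x)$. By the Kolmogorov--Riesz theorem and Markov's inequality, the laws of the $u_n$ are tight on $\mathcal X$.

We now use the argument of Gy\"ongy and Krylov \cite{GK}. Take any two subsequences. By tightness, the pairs $(u_n,u_{n'})$ have a stably convergent subsequence \cite{JM}. That is, there is a probability measure on $\Omega\times\mathcal X^2$, with first marginal $\mathbb P$, such that expectations converge for all bounded measurable functionals that are continuous in the $\mathcal X^2$ variable. Let $(u,\tilde u)$ be the canonical pair. Enlarge $\mathcal F_t$ by the restriction of this pair to $[0,t]$. The increments of $W$ and $N$ after time $t$ remain independent of the enlarged $\sigma$-field, because this independence passes to the limit.

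Both $u$ and $\tilde u$ are Kru\v{z}kov solutions of \eqref{eq}. To see this, fix $\beta$ and $\psi$. The identity
\[
(A_n)_\beta(v)=\beta'(v)A_n(v)-\int_0^v\beta''A_n\,dk
\]
and its analogue for $f_n$ contain no derivatives of the nonlinearities. So the entropy fluxes converge locally uniformly, with uniform linear growth. The It\^o terms also converge, and all Lebesgue integrals in $\mathcal E$ pass to the limit.

The integrands of the two stochastic integrals are Lipschitz functions of $u_n$, with constants $C$ and $C(1\wedge|z|)$. Divide $(0,T)$ into steps of length $h$. On each step, replace $u_n$ by its average over the preceding step, and freeze $\psi$ in time. Also replace $\sigma_n,\eta_n$ by $\sigma,\eta$ and discard the jumps with $|z|<h$. By the It\^o isometry, the common modulus and the fourth moments, the error tends to zero in $L^2(\Omega)$ as $n\to\infty$ and then $h\to0$. The same approximation is valid for $u$ and $\tilde u$. The approximating integrals are continuous functionals on $\mathcal X$, so they pass to the limit. Hence $\mathcal E(\beta,\psi)\ge0$ for both processes.

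By part (i), $u=\tilde u$. Therefore $(u_n)$ is Cauchy in probability in $\mathcal X$, and by uniform integrability it converges in $L^1(\Omega;\mathcal X)$. The passage to the limit just described shows that its limit is a Kru\v{z}kov solution on the original probability space.
\end{proof}

\section{Order-Preserving Semigroups}\label{s6}
Crandall and Majda \cite{CM} observed that monotonicity of a scheme implies Kru\v{z}kov's inequalities. Since these inequalities are now sufficient, their observation characterizes the solution of the anisotropic problem without any mention of entropies.

\begin{thm}
Let $f$ and $A$ be locally Lipschitz, with $A'$ symmetric and nonnegative. Let $(S_t)_{t\ge0}$ be a semigroup on $L^\infty(\R^d)$ that preserves order and fixes constants. Suppose that each trajectory $t\mapsto S_tu_0$ is continuous in $L^1_{\rm loc}$ and solves $\partial_tu+\dv f(u)=D^2\!:\!A(u)$ in distributions. Then $S_tu_0$ is the unique bounded Kru\v{z}kov solution with initial value $u_0$. In particular, there is at most one such semigroup.
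\end{thm}

\begin{proof}
Let $u(t)=S_tu_0$, which is bounded by comparison with constants. Put $v(t)=\max(u(t),k)$. Order preservation gives $v(t+h)\le S_hv(t)$. For a test function $\psi\ge0$, the weak formulation for the trajectory starting at $v(t)$ yields
\[
\int\big(v(t+h)-v(t)\big)\psi(t)\,dx\le\int_0^h\!\!\int\big\{f(S_lv(t))\cdot\nabla\psi(t)+A(S_lv(t))\!:\!D^2\psi(t)\big\}\,dx\,dl .
\]
Integrate in $t$, divide by $h$, and let $h\downarrow0$. By dominated convergence, $v$ is a weak subsolution with initial value $\max(u_0,k)$. Together with the equation for $u$, this gives \eqref{VH}. The Main Corollary completes the proof.
\end{proof}

\end{document}
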